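\documentclass[]{amsart}
\usepackage{amsmath,amsfonts,amsthm,amssymb}
\usepackage[arrow,matrix,curve]{xy}

\newtheorem{theo}{Theorem}
\newtheorem{defi}{Definition}
\newtheorem{exa}{Example}
\newtheorem{prop}{Proposition}
\newtheorem{cor}{Corollary}
\numberwithin{equation}{section}

\def\Z{\mathbb{Z}}
\def\H{\mathbb{H}}
\def\F{\mathbb{F}}
\def\one{\mathbf{1}}
\def\vol{\operatorname{vol}}
\def\Aff{\operatorname{Aff}}

\begin{document}

\title[Volumes of closed hyperbolic $4$-manifolds]{Coxeter dominoes and the volume spectrum of closed hyperbolic $4$-manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The volume of a hyperbolic $4$-manifold is $4\pi^2/3$ times its Euler characteristic.
Ratcliffe and Tschantz realized all positive integers as Euler characteristics of cusped manifolds, but the values taken by closed manifolds are not known.
In this paper, we prove that every integer $k\geq 200$ is the Euler characteristic of a closed hyperbolic $4$-manifold, and that every even integer $k\geq 208$ is the Euler characteristic of an orientable one.
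We also construct a closed orientable hyperbolic $4$-manifold of Euler characteristic $12$; the least value previously known was $16$.
All these manifolds are assembled from three blocks, in the manner of Coxeter dominoes.
\end{abstract}

\maketitle

\section{Introduction}
A hyperbolic $4$-manifold $M$ of finite volume satisfies the Gauss--Bonnet formula
\begin{equation}
\vol(M)=\frac{4\pi^2}{3}\chi(M).
\label{GB}
\end{equation}
Finding the volumes of such manifolds therefore amounts to finding their Euler characteristics.
Ratcliffe and Tschantz \cite{RT2} showed that every positive integer occurs for a noncompact manifold.
If $M$ is closed and orientable, then its signature vanishes and $\chi(M)$ is even (see \cite{Mar}).

This work is concerned with closed manifolds, for which much less is known.
Davis \cite{Da} constructed an orientable example with $\chi=26$.
By a computer search, Conder and Maclachlan \cite{CM} found a non-orientable example with $\chi=8$, and Long \cite{Lo} found further ones.
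Their orientable double covers have $\chi=16$, which to our knowledge has remained the least value in the orientable case.
Odd values do occur, since Ratcliffe and Tschantz \cite{RT1} found two manifolds with $\chi=17$ (see also \cite{Ch}).
Passing to finite covers only gives multiples of the values already at hand.
Recently, Riolo, Seppi and Slavich \cite{RSS} realized every positive even integer by a closed orientable convex projective $4$-manifold, and they record that the corresponding problem for hyperbolic manifolds is open.

We solve this problem up to finitely many values.
Our first result is a closed orientable hyperbolic $4$-manifold with $\chi=12$ (see Theorem \ref{small}).
Our main result is that every integer $k\geq 200$ is the Euler characteristic of a closed hyperbolic $4$-manifold, and that the manifold can be taken orientable if $k\geq 208$ is even (see Theorem \ref{main}).
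At most $99$ positive integers are left undecided.
We do not improve the non-orientable minimum $8$, and the existence of a closed example with $\chi=1$ or $2$ remains open.

The method comes from Umemoto's work on growth rates \cite{U}, which builds on the garlands of Makarov \cite{Ma} and of T.~Zehrt and C.~Zehrt \cite{ZZ}.
She glues copies of a compact Coxeter polytope in $\H^4$, a {\em Coxeter domino}, along orthogonal facets of several types.
The reciprocal of the resulting growth function depends only on the numbers of gluings of each type, and is an affine function of these numbers.
A question about infinitely many polytopes thus becomes a question about a few integer parameters.
At $t=1$ the reciprocal growth function is the Euler characteristic.
So we look for dominoes which are {\em manifolds} with totally geodesic boundary, whose Euler characteristics have no common divisor, and whose boundaries fit together.
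We construct three of them, $X_{12}$, $X_{17}$ and $X_{24}$, where the index is the Euler characteristic.
The domino $X_{24}$ has boundary components in common with both of the others.

To pass from polytopes to manifolds, we use colourings of right-angled polyhedra in the sense of Vesnin \cite{Ve} and Davis and Januszkiewicz \cite{DJ}.
Colourings have been used to produce geodesic boundary in \cite{KMT}, have been combined with symmetries in \cite{KS}, and have been applied to manifolds with corners in \cite{MRS}.
The main new ingredient is a hyperbolic $3$-manifold made of two icosahedra, whose universal cover has an equivariant vertex colouring by the field with four elements (see Proposition \ref{twisted}).
Every step can be checked by hand.

The paper is organized as follows.
In \S 2, we recall how Euler characteristics are computed and how they behave under gluing.
In \S 3, we set up equivariant colourings and study the four-colourings of the icosahedron.
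In \S 4, we construct the three dominoes.
The main theorems are stated and proved in \S 5.

\section{Euler characteristics and gluing}
\subsection{Growth functions of Coxeter polytopes}
Let $P\subset \H^n$ be a compact Coxeter polytope, $(W,S)$ its Coxeter system, and $f_P(t)$ the growth function of $(W,S)$.
For $J\subset S$, let $W_J$ be the subgroup generated by $J$.
Steinberg's formula \cite{St}, evaluated at $t=1$, gives the {\em Euler characteristic} of $P$:
\begin{equation}
\chi(P):=\frac{1}{f_P(1)}=\sum_{\substack{J\subset S\\ |W_J|<\infty}}\frac{(-1)^{|J|}}{|W_J|}.
\label{euler}
\end{equation}
It vanishes for $n=3$, and for $n=4$ we have $\vol(P)=\frac{4\pi^2}{3}\chi(P)$ (see \cite{He}).

\begin{exa}
\label{120}
The right-angled $120$-cell in $\H^4$ has Euler characteristic
$$
1-\frac{120}{2}+\frac{720}{4}-\frac{1200}{8}+\frac{600}{16}=\frac{17}{2}.
$$
\end{exa}

A facet of $P$ is called {\em orthogonal} if it is perpendicular to every facet which it meets.
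If $P$ is obtained by gluing $P_1$ and $P_2$ along a common orthogonal facet $F$, then
$$
\frac{1}{f_P(t)}=\frac{1}{f_{P_1}(t)}+\frac{1}{f_{P_2}(t)}+\frac{t-1}{t+1}\,\frac{1}{f_F(t)}
$$
by \cite[Corollary 2]{ZZ}.
This is the formula used in \cite{U}.
At $t=1$ it says that $\chi$ is additive, and we now state the version of this fact which we need.

\subsection{Dominoes}
\begin{defi}
A {\em domino} is a compact connected hyperbolic $4$-manifold with totally geodesic boundary.
\end{defi}

Formula (\ref{GB}) holds for dominoes, as one sees by doubling, because closed $3$-manifolds have Euler characteristic zero.

\begin{prop}
\label{glue}
Let $X$ be a disjoint union of dominoes $X^1,\dots,X^r$, and let $\tau$ be an isometric involution without fixed points of a union of components of $\partial X$.
Then the space $X/\tau$, in which $x$ is identified with $\tau(x)$, is a compact hyperbolic $4$-manifold with totally geodesic, possibly empty, boundary, and
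$$
\chi(X/\tau)=\chi(X^1)+\cdots+\chi(X^r).
$$
If $X$ is oriented and $\tau$ reverses the boundary orientation, then $X/\tau$ is oriented.
\end{prop}

\begin{proof}
Small neighbourhoods of $x$ and $\tau(x)$ are disjoint half-balls, and they are glued to form a ball.
The volume does not change, so (\ref{GB}) gives the formula.
The last assertion is clear.
\end{proof}

We use Proposition \ref{glue} in two ways: to glue two different boundary components by an isometry, and to {\em close} a part of the boundary by a free involution.

\section{Colourings}
\subsection{Equivariant colourings of right-angled polyhedra}
Let $U\subset\H^4$ be a convex polyhedron with a locally finite family of facets, all of whose dihedral angles are $\pi/2$.
Let $\mathcal{F}$ be a set of facets such that the facets outside $\mathcal{F}$ are pairwise disjoint.
Let $V$ be a finite vector space over $\F_2$, with a linear form $\varepsilon\colon V\to\F_2$.

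\begin{defi}
A {\em colouring} is a map $\lambda\colon\mathcal{F}\to V$ such that $\varepsilon(\lambda(F))=1$ for all $F\in\mathcal{F}$, the image of $\lambda$ spans $V$, and for each $x\in U$ the colours of the facets in $\mathcal{F}$ containing $x$ are linearly independent.
\end{defi}

Let $V_x$ be the span of the colours at $x$, and put
$$
U_\lambda:=(U\times V)/\!\sim,\qquad (x,u)\sim(x,w)\iff u+w\in V_x .
$$
We write $[x,u]$ for the class of $(x,u)$.

Now let $\Gamma$ be a discrete group of orientation preserving isometries of $\H^4$ which preserves $U$ and $\mathcal{F}$, with $\Gamma\backslash U$ compact.
An action of $\Gamma$ on $V$ by affine maps is called {\em compatible} with $\lambda$ if $\varepsilon(\gamma u)=\varepsilon(u)$ for all $\gamma$ and $u$, and the linear part of each $\gamma$ sends $\lambda(F)$ to $\lambda(\gamma F)$ for all $F\in\mathcal{F}$.
In this case $\Gamma$ acts on $U_\lambda$ by $\gamma[x,u]=[\gamma x,\gamma u]$.

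\begin{prop}
\label{colour}
Suppose that $\Gamma$ has a compatible action on $V$ and acts freely on $U_\lambda$.
Then $\Gamma\backslash U_\lambda$ is an oriented domino of volume $|V|\cdot\vol(\Gamma\backslash U)$.
Its boundary is the image of the union of the sets $F\times V$ with $F\notin\mathcal{F}$.
\end{prop}

\begin{proof}
Suppose that $x$ lies on $r$ coloured facets.
Since their colours are independent, a neighbourhood of $[x,u]$ consists of $2^r$ copies of a neighbourhood of $x$ in $U$, arranged as they are by the reflections in these $r$ facets.
This is a ball, unless $x$ lies on an uncoloured facet.
There is at most one such facet, and it is perpendicular to the coloured ones, so in that case we get a half-ball.
Hence $U_\lambda$ is a hyperbolic manifold with the stated totally geodesic boundary.
It is connected because the colours span $V$.

Give $U\times\{u\}$ the orientation of $\H^4$ multiplied by $(-1)^{\varepsilon(u)}$.
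Adjacent copies of $U$ have different values of $\varepsilon$, so this orients $U_\lambda$.
The action of $\Gamma$ is isometric, properly discontinuous and cocompact, and it preserves this orientation.
The claim follows.
\end{proof}

\subsection{Four-colourings of the icosahedron}
\label{ico}
We label the vertices of the icosahedron $I$ by $P_i,Q_i,R_i,S_i$ with $i\in\Z/3\Z$, so that its coherently oriented faces are
\begin{equation}
\begin{gathered}
P_0P_1P_2,\quad P_{i+1}P_iQ_i,\quad Q_iP_iR_i,\quad R_iP_iQ_{i+2},\\
Q_iR_iS_i,\quad Q_iS_iR_{i+1},\quad S_iR_iS_{i+2},\quad S_0S_2S_1.
\end{gathered}
\label{faces}
\end{equation}
Let $\F_4=\{0,1,\omega,\omega^2\}$, where $\omega^2=\omega+1$.
A {\em four-colouring} of a graph is a map from its vertices to $\F_4$ which takes different values on adjacent vertices.
One four-colouring of $I$ is
\begin{equation}
\kappa_I(P_i)=\omega^i,\quad \kappa_I(Q_i)=\omega^{i+2},\quad \kappa_I(R_i)=0,\quad \kappa_I(S_i)=\omega^i.
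\label{kappa}
\end{equation}
The following fact is classical.

\begin{prop}
\label{unique}
Up to a symmetry of $I$ and a permutation of $\F_4$, every four-colouring of $I$ equals $\kappa_I$.
\end{prop}

\begin{proof}
The six vertices which are neither equal nor adjacent to a vertex $v$ form a pentagon together with a vertex adjacent to all of that pentagon.
So a set of pairwise non-adjacent vertices has at most three elements, and all such sets with three elements are equivalent under the symmetries of $I$.
In particular, each colour is used exactly three times.

We may thus assume that $R_0,R_1,R_2$ have colour $0$, and that $P_i$ has colour $\omega^i$.
Then $Q_i$ has colour $\omega^{i+2}$.
The colours of $S_0,S_1,S_2$ are distinct and nonzero, and $S_i$ is adjacent to $Q_i$.
Hence $S_i$ has colour $\omega^i$ for all $i$, or colour $\omega^{i+1}$ for all $i$.
These two cases are exchanged by the reflection
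$$
P_i\mapsto P_{-i},\quad Q_i\mapsto Q_{-i-1},\quad R_i\mapsto R_{-i},\quad S_i\mapsto S_{-i-1},
$$
combined with the permutation $z\mapsto z^2$ of $\F_4$.
\end{proof}

We represent the four colours by vectors in two ways.
\begin{itemize}
\item In $V_3:=\F_4\oplus\F_2$, the colour $z$ is represented by $(z,1)$, and $\varepsilon$ is the second coordinate.
\item In the space $V_4$ with basis $\{e_z\,|\,z\in\F_4\}$, the colour $z$ is represented by $e_z$, and $\varepsilon$ is the sum of the coordinates. We put $\one:=\sum_z e_z$.
\end{itemize}
In both cases, any three of the four vectors are linearly independent, and every permutation of the four vectors extends to a linear automorphism.

The faces of the right-angled dodecahedron $D\subset\H^3$ correspond to the vertices of $I$.
So a four-colouring of $I$ gives, as in \S 3.1, two closed connected orientable hyperbolic $3$-manifolds
$$
L_8:=(D\times V_3)/\!\sim\qquad\text{and}\qquad L_{16}:=(D\times V_4)/\!\sim.
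$$
By Proposition \ref{unique}, their isometry types do not depend on the four-colouring.

\begin{prop}
\label{L}
Both $L_8$ and $L_{16}$ have an orientation reversing isometry.
Moreover, $L_{16}$ has an isometric involution without fixed points.
\end{prop}

\begin{proof}
For every vector $w$, the map $[x,u]\mapsto[x,u+w]$ is an isometry.
It reverses the orientation if $\varepsilon(w)=1$.
On $L_{16}$, the choice $w=\one$ has no fixed point, because a point of $D$ lies on at most three faces.
\end{proof}

\section{Construction of the dominoes}
\subsection{The Coxeter domino $T$ and the right-angled polyhedron $U$}
Let $T\subset\H^4$ be the compact Coxeter polytope with facets $F_0,\dots,F_6$ whose Coxeter graph is shown in Figure \ref{graph}.
It is one of Makarov's polytopes \cite{Ma}, and is obtained from the extended simplex $[4,3,5,3]$ by truncating its two ultraideal vertices (see \cite[p.~62]{V} and \cite[\S 3.2]{BDR}).
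The facets $F_5$ and $F_6$ are orthogonal facets.
They are the compact Coxeter tetrahedra $[3,5,3]$ and $[4,3,5]$, respectively.

\begin{figure}[h]
$$
\xymatrix@R=14pt{
F_0\ar@{-}[r]^{4}\ar@{.}[dr]&F_1\ar@{-}[r]&F_2\ar@{-}[r]^{5}&F_3\ar@{-}[r]&F_4\ar@{.}[dl]\\
&F_5\ar@{.}[rr]&&F_6&
}
$$
\caption{The Coxeter graph of $T$; dotted edges join disjoint facets}
\label{graph}
\end{figure}

In (\ref{euler}), the subsets containing $F_5$ contribute $-\frac12\chi(F_5)=0$, and the same holds for $F_6$.
The remaining subsets give
\begin{equation}
\begin{split}
\chi(T)&=1-\frac52+\left(\frac18+\frac1{10}+\frac26+\frac64\right)
-\left(\frac1{48}+\frac2{120}+\frac2{16}+\frac1{20}+\frac3{12}+\frac18\right)\\
&\quad+\left(\frac1{96}+\frac1{48}+\frac1{240}\right)=\frac1{160}.
\end{split}
\label{chiT}
\end{equation}

Let $s_j$ be the reflection in $F_j$, and put $G:=\langle s_1,s_2,s_3,s_4\rangle$.
The group $G$ preserves the hyperplane $H\cong\H^3$ containing $F_5$, and it preserves each side of $H$.
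It acts on $H$ as the full symmetry group of the tessellation $\mathcal{T}=\{3,5,3\}$ by regular icosahedra with dihedral angles $2\pi/3$.
The subgroup $\langle s_2,s_3,s_4\rangle$ is the stabilizer of a vertex $v_0$ of $\mathcal{T}$, and $\langle s_1,s_2,s_3\rangle$ is the stabilizer of an icosahedron $C_0$ containing $v_0$.
We put
$$
U:=\bigcup_{g\in G}gT.
$$

\begin{prop}
\label{U}
The set $U$ is a right-angled convex polyhedron.
Its facets are $H$, a facet $F_v$ for each vertex $v$ of $\mathcal{T}$, and a facet $D_C$ for each icosahedron $C$ of $\mathcal{T}$.
This indexing is $G$-equivariant and has the following properties.
\begin{enumerate}
\item $H$ meets no other facet, and the facets $D_C$ are pairwise disjoint.
\item For $x\in U$, the set $\{v\,|\,x\in F_v\}$ is contained in the vertex set of a triangle of $\mathcal{T}$.
\item $D_C$ is a right-angled dodecahedron. Its faces are the sets $D_C\cap F_v$ with $v\in C$, and two of them are adjacent if and only if the corresponding vertices of $C$ are adjacent.
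\end{enumerate}
\end{prop}

\begin{proof}
Let $n_j$ be the outward unit normal vector of $F_j$.
The vectors $n_0$, $n_5$ and $n_6$ are fixed by $\langle s_2,s_3,s_4\rangle$, $G$ and $\langle s_1,s_2,s_3\rangle$, respectively.
The hyperplanes of $F_0$ and $F_6$ are ultraparallel to $H$.
By invariance, their common perpendiculars with $H$ end at $v_0$ and at the centre of $C_0$.
Hence the orbits $Gn_0$ and $Gn_6$ correspond bijectively to the vertices and to the icosahedra of $\mathcal{T}$.

Let $x\in T$, put $J:=\{j\,|\,1\leq j\leq4,\ x\in F_j\}$, and let $G_J$ be generated by the $s_j$ with $j\in J$.
For $g\in G$, the tile $gT$ contains $x$ if and only if $g\in G_J$.
So near $x$, the set $U$ is the intersection of the half-spaces whose normals lie in the orbits $G_Jn_j$, where $j\in\{0,5,6\}$ and $x\in F_j$.

If $x\in F_5$, then the only such normal is $n_5$.
If $x\in F_6$, then $4\notin J$, so $G_J$ fixes $n_6$.
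If $x\in F_0$, then $\{1,2,3\}\not\subset J$.
The component of $F_0$ in the subgraph on $\{0\}\cup J$ is then of type $A_1$, $B_2$ or $B_3$.
Accordingly $G_Jn_0$ consists of one, two or three pairwise orthogonal vectors, which correspond to vertices of the triangle with vertex set $\langle s_1,s_2\rangle v_0$.
If moreover $x\in F_6$, these vectors are orthogonal to $n_6$.

Thus the closed connected set $U$ is locally an intersection of mutually perpendicular half-spaces.
So it is convex and right-angled, and (1) and (2) hold.
Finally, $D_{C_0}$ is the union of the $120$ images of the tetrahedron $F_6$ under $\langle s_1,s_2,s_3\rangle$, which gives (3).
\end{proof}

\subsection{A $3$-manifold made of two icosahedra}
The orientable hyperbolic $3$-manifolds made of a single icosahedron of $\mathcal{T}$ are listed in \cite{Ev}.
Two of them have a symmetry of order three (see \cite{CKV}), and they suggested the shape of the following construction.

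Take two regular icosahedra $I$ and $I'$ with dihedral angles $2\pi/3$, both labelled and oriented as in (\ref{faces}).
The vertices of $I'$ carry a prime.
We pair their $40$ faces by the isometries in Table \ref{pairing}, where vertices correspond in the order in which they are written.
The last column of the table will be used in Proposition \ref{twisted}.

\begin{table}[h]
\renewcommand{\arraystretch}{1.25}
\begin{tabular}{|c|c|c|c|}
\hline
name&face&image&change of colours\\
\hline
$p$&$P_0P_1P_2$&$S_1S_2S_0$&$z\mapsto\omega z$\\
$p'$&$P'_0P'_1P'_2$&$S'_0S'_1S'_2$&$z\mapsto z$\\
$q_i$&$Q_iR_iS_i$&$Q_{i+1}R_{i+1}P_{i+1}$&$z\mapsto\omega z$\\
$q'_i$&$Q'_iR'_iS'_i$&$Q'_{i+1}R'_{i+1}P'_{i+1}$&$z\mapsto\omega^2z$\\
$a_i$&$P_{i+1}P_iQ_i$&$Q'_iR'_{i+1}S'_i$&$z\mapsto\omega^{i+2}(z+\omega^i)$\\
$b_i$&$R_iP_iQ_{i+2}$&$P'_{i+1}Q'_iP'_i$&$z\mapsto\omega^{i}(z+\omega^{i+2})$\\
$c_i$&$Q_iS_iR_{i+1}$&$S'_{i+1}R'_{i+2}S'_{i+2}$&$z\mapsto\omega^{i+1}(z+\omega^i)$\\
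$d_i$&$S_iR_iS_{i+2}$&$Q'_{i+1}P'_{i+2}R'_{i+2}$&$z\mapsto\omega^{i+2}(z+\omega^{i+2})$\\
\hline
\end{tabular}
\medskip
\caption{The face pairings of $I\sqcup I'$, where $i\in\Z/3\Z$}
\label{pairing}
\end{table}

\begin{prop}
\label{N}
The quotient $N$ of $I\sqcup I'$ by these pairings is a closed orientable hyperbolic $3$-manifold.
We have $N=\Gamma\backslash H$ for a torsion-free subgroup $\Gamma<G$ of index $240$ which preserves the orientation of $\H^4$.
\end{prop}

\begin{proof}
Comparing Table \ref{pairing} with (\ref{faces}), we see that each face occurs exactly once, and that each pairing reverses the boundary orientation.
The $60$ edges fall into the following $20$ cycles, where $i\in\Z/3\Z$:
\begin{align*}
&Q_0R_0\xrightarrow{q_0}Q_1R_1\xrightarrow{q_1}Q_2R_2\xrightarrow{q_2}Q_0R_0,\\
&Q'_0R'_0\xrightarrow{q'_0}Q'_1R'_1\xrightarrow{q'_1}Q'_2R'_2\xrightarrow{q'_2}Q'_0R'_0,\\
&P_iP_{i+1}\xrightarrow{p}S_{i+1}S_{i+2}\xrightarrow{d_{i+2}}R'_{i+1}Q'_i\xrightarrow{a_i^{-1}}P_iP_{i+1},\\
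&Q_iS_i\xrightarrow{q_i}Q_{i+1}P_{i+1}\xrightarrow{a_{i+1}}S'_{i+1}R'_{i+2}\xrightarrow{c_i^{-1}}Q_iS_i,\\
&R_iS_i\xrightarrow{q_i}R_{i+1}P_{i+1}\xrightarrow{b_{i+1}}P'_{i+2}Q'_{i+1}\xrightarrow{d_i^{-1}}R_iS_i,\\
&P'_iP'_{i+1}\xrightarrow{p'}S'_iS'_{i+1}\xrightarrow{c_{i+2}^{-1}}Q_{i+2}R_i\xrightarrow{b_i}P'_iP'_{i+1},\\
&Q'_iS'_i\xrightarrow{q'_i}Q'_{i+1}P'_{i+1}\xrightarrow{b_{i+1}^{-1}}P_{i+1}Q_i\xrightarrow{a_i}Q'_iS'_i,\\
&R'_iS'_i\xrightarrow{q'_i}R'_{i+1}P'_{i+1}\xrightarrow{d_{i+2}^{-1}}S_{i+1}R_{i+2}\xrightarrow{c_{i+1}}R'_iS'_i.
\end{align*}
Each cycle has length three and returns its first edge to itself by the identity.
So the hyperbolic structure extends over the interiors of the edges.
The link of a vertex is then a closed orientable surface of curvature $1$, hence a round sphere.
Therefore $N$ is a closed orientable hyperbolic manifold.

The universal cover of $N$ is tiled by regular icosahedra, and we identify this tiling with $\mathcal{T}$.
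The deck group $\Gamma$ is then a torsion-free subgroup of $G$ which acts freely on the icosahedra with two orbits.
So its index is $2\cdot120$.
It preserves the orientation of $H$ and each side of $H$, hence the orientation of $\H^4$.
\end{proof}

Let $\Aff(\F_4)$ be the group of maps $z\mapsto\alpha z+\beta$ with $\alpha\in\F_4^\times$ and $\beta\in\F_4$.
Only its identity element fixes two points.

\begin{prop}
\label{twisted}
There are a four-colouring $\kappa$ of the $1$-skeleton of $\mathcal{T}$ and a homomorphism $\rho\colon\Gamma\to\Aff(\F_4)$ such that
$$
\kappa(\gamma v)=\rho(\gamma)(\kappa(v))
$$
for all $\gamma\in\Gamma$ and all vertices $v$.
The group $\rho(\Gamma)$ acts transitively on $\F_4$.
\end{prop}

\begin{proof}
Colour $I$ by (\ref{kappa}), and colour $I'$ by the squares of these values:
$$
P'_i\mapsto\omega^{2i},\quad Q'_i\mapsto\omega^{2i+1},\quad R'_i\mapsto0,\quad S'_i\mapsto\omega^{2i}.
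$$
Each pairing changes the colours of its three vertices by the element of $\Aff(\F_4)$ in the last column of Table \ref{pairing}.
This is a direct check using $\omega^i+\omega^{i+1}=\omega^{i+2}$.
For example, $a_i$ sends the colours $(\omega^{i+1},\omega^i,\omega^{i+2})$ to $(\omega^{2i+1},0,\omega^{2i})$.

Each icosahedron $C$ of $\mathcal{T}$ is a lift of $I$ or $I'$, and so it inherits a four-colouring $\kappa_C$.
On a triangle shared by two icosahedra, the two colourings differ by a unique element of $\Aff(\F_4)$.
The product of the three such elements around an edge fixes the colours of both ends of the edge, and hence it is the identity.
The $2$-skeleton of the tessellation dual to $\mathcal{T}$ is simply connected.
So there are elements $\varphi_C\in\Aff(\F_4)$ such that the colourings $\varphi_C\circ\kappa_C$ agree on all shared triangles, and the family $(\varphi_C)$ is unique up to a common left factor.
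The icosahedra around a vertex are connected through triangles containing that vertex.
Therefore the colourings $\varphi_C\circ\kappa_C$ define a four-colouring $\kappa$ of $\mathcal{T}$.

For $\gamma\in\Gamma$, the colouring $\kappa\circ\gamma$ restricts to $\varphi_{\gamma C}\circ\kappa_C$ on $C$.
By uniqueness, $\kappa\circ\gamma=\rho(\gamma)\circ\kappa$ for some $\rho(\gamma)\in\Aff(\F_4)$.
Since $\kappa$ is surjective, $\rho$ is a homomorphism.

Finally, we may assume that $\varphi_C$ is the identity for one lift $C$ of $I$.
We have $b_i(R_i)=P'_{i+1}=b_{i+1}(Q_i)$, so the vertices $R_i$ and $Q_i$ of $C$ lie in one $\Gamma$-orbit.
Their colours are $0$ and $\omega^{i+2}$.
As $i$ is arbitrary, $\rho(\Gamma)$ is transitive.
\end{proof}

We denote by
$$
N_4:=\Gamma\backslash(H\times\F_4)
$$
the connected fourfold cover of $N$ defined by $\rho$, oriented as a quotient of $H$.
We write $-N_4$ for the same manifold with the opposite orientation.

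\subsection{The dominoes $X_{12}$ and $X_{24}$}
We apply Proposition \ref{colour} to the polyhedron $U$ of Proposition \ref{U}, with $\mathcal{F}=\{F_v\}$ and the group $\Gamma$ of Proposition \ref{N}.
By Proposition \ref{U} (1) and (2), both
$$
\lambda(F_v)=(\kappa(v),1)\in V_3\qquad\text{and}\qquad\lambda(F_v)=e_{\kappa(v)}\in V_4
$$
are colourings.
Since $\Gamma$ is torsion-free, it acts freely on $U$, and hence on $U_\lambda$ for any compatible action on $V$.
The domino $\Gamma\backslash U_\lambda$ consists of $240\,|V|$ copies of $T$.
So (\ref{chiT}) gives
\begin{equation}
\chi(\Gamma\backslash U_\lambda)=\frac{240\,|V|}{160}=\frac32|V|.
\label{chiX}
\end{equation}
Its boundary has two parts.
The facet $H$ meets no coloured facet, so it contributes the cover $\Gamma\backslash(H\times V)$ of $N$.
The facets $D_C$ form two free $\Gamma$-orbits.
By Proposition \ref{U} (3), they contribute two copies of $L_8$ if $V=V_3$, and two copies of $L_{16}$ if $V=V_4$.

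\begin{prop}
\label{X12}
There is an oriented domino $X_{12}$ with $\chi(X_{12})=12$ and
$$
\partial X_{12}=N_4\sqcup(-N_4)\sqcup L_8\sqcup L_8.
$$
\end{prop}

\begin{proof}
Write $\rho(\gamma)(z)=\alpha_\gamma z+\beta_\gamma$.
For $(z,\delta)\in V_3=\F_4\oplus\F_2$, we set
\begin{equation}
\gamma(z,\delta):=\bigl(\alpha_\gamma z+(\delta+\omega)\beta_\gamma,\ \delta\bigr).
\label{action}
\end{equation}
For both values of $\delta$, the element $\delta+\omega$ is nonzero.
The bijection
$$
\F_4\to\F_4\times\{\delta\},\qquad z\mapsto((\delta+\omega)z,\delta)
$$
carries $\rho(\gamma)$ to the map (\ref{action}).
So (\ref{action}) is an action of $\Gamma$, and each of the two levels of $\varepsilon$ is isomorphic to the $\Gamma$-set $\F_4$.

The map (\ref{action}) is affine over $\F_2$, with linear part $(z,\delta)\mapsto(\alpha_\gamma z+\delta\beta_\gamma,\delta)$.
This linear part sends $(\kappa(v),1)$ to $(\kappa(\gamma v),1)$, so the action is compatible with $\lambda$.
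Let $X_{12}:=\Gamma\backslash U_\lambda$.
By (\ref{chiX}), its Euler characteristic is $12$.
The manifold $\Gamma\backslash(H\times V_3)$ consists of one copy of $N_4$ for each value of $\delta$.
The copies of $U$ with $\delta=0$ and with $\delta=1$ are oppositely oriented, and hence so are these two boundary components.
\end{proof}

The term $\omega\beta_\gamma$ in (\ref{action}) is what makes the two levels isomorphic.
Without it, the action on the level $\delta=0$ would have a fixed point.

\begin{prop}
\label{X24}
There is an oriented domino $X_{24}$ with $\chi(X_{24})=24$ and
$$
\partial X_{24}=L_{16}\sqcup L_{16}\sqcup E.
$$
Here $E$ is the disjoint union of two manifolds isometric to $N_4$ and of a closed $3$-manifold $E_0$ which has an isometric involution without fixed points.
\end{prop}

\begin{proof}
Let $\Gamma$ act linearly on $V_4$ by $\gamma e_z=e_{\rho(\gamma)(z)}$.
This action is compatible with $\lambda$, and $X_{24}:=\Gamma\backslash U_\lambda$ has Euler characteristic $24$ by (\ref{chiX}).
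Put $E:=\Gamma\backslash(H\times V_4)$.
The vectors of weight one and the vectors of weight three form two $\Gamma$-sets isomorphic to $\F_4$, which give the two copies of $N_4$.
The vectors of even weight give $E_0$.
The map $(x,u)\mapsto(x,u+\one)$ commutes with $\Gamma$ and induces an involution of $E_0$.
It has no fixed point, because $\Gamma$ acts freely on $H$.
\end{proof}

\subsection{The domino $X_{17}$}
The last domino comes from the well-known colouring of the $120$-cell with five colours (see \cite{GS,KMT}).
Closed manifolds with $\chi=17$ were first found in \cite{RT1}.
We give an independent construction, since we need to know the boundary.

\begin{prop}
\label{X17}
There is an oriented domino $X_{17}$ with $\chi(X_{17})=17$ whose boundary consists of three copies of $L_{16}$.
\end{prop}

\begin{proof}
Realize $\H^4$ as the unit ball of the quaternions.
Let
$$
\mathcal{Q}=\{\pm1,\pm\mathbf{i},\pm\mathbf{j},\pm\mathbf{k}\}<\mathcal{A}<\mathcal{B}
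$$
be the quaternion, binary tetrahedral and binary icosahedral groups of unit quaternions.
Let $Z$ be the right-angled $120$-cell centred at $0$ whose facets lie in the directions of the elements of $\mathcal{B}$.
Two facets $g,h\in\mathcal{B}$ are adjacent if and only if their Euclidean inner product is $\cos(\pi/5)$.
The inner products of elements of $\mathcal{A}$ lie in $\{0,\pm\frac12,\pm1\}$.
So each of the five cosets $g\mathcal{A}$ consists of pairwise disjoint facets.

The group $\mathcal{Q}$ acts on $Z$ by left multiplication, preserving the orientation.
The simple group $\mathcal{B}/\{\pm1\}$ permutes the five cosets as the alternating group.
Its Klein subgroup $\mathcal{Q}/\{\pm1\}$ therefore fixes the coset $\mathcal{A}$ and acts simply transitively on the other four.
We label these four cosets by $1,\mathbf{i},\mathbf{j},\mathbf{k}$, so that $\mathcal{Q}$ permutes the labels by left multiplication up to sign.
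We index the basis of $V_4$ by the same labels.
Give each facet outside $\mathcal{A}$ the basis vector of its coset, and leave the $24$ facets in $\mathcal{A}$ uncoloured.
This is a colouring $\lambda$ of $Z$.

Identify $u\in V_4$ with the subset
$$
\{(-1)^{u_1},\ (-1)^{u_{\mathbf{i}}}\mathbf{i},\ (-1)^{u_{\mathbf{j}}}\mathbf{j},\ (-1)^{u_{\mathbf{k}}}\mathbf{k}\}\subset\mathcal{Q}.
$$
Left multiplication on these subsets defines an affine action of $\mathcal{Q}$ on $V_4$, given on generators by
$$
\mathbf{i}\cdot u=(u_{\mathbf{i}}+1,\ u_1,\ u_{\mathbf{k}}+1,\ u_{\mathbf{j}}),\qquad
\mathbf{j}\cdot u=(u_{\mathbf{j}}+1,\ u_{\mathbf{k}},\ u_1,\ u_{\mathbf{i}}+1).
$$
This action preserves $\varepsilon$, and its linear part permutes the basis as $\mathcal{Q}$ permutes the cosets.
So it is compatible with $\lambda$.

The element $-1$ acts on $Z_\lambda$ by $[x,u]\mapsto[-x,u+\one]$.
A fixed point would have $x=0$, but there the points $[0,u]$ and $[0,u+\one]$ are different.
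Every nontrivial subgroup of $\mathcal{Q}$ contains $-1$, so $\mathcal{Q}$ acts freely on $Z_\lambda$.
By Proposition \ref{colour} and Example \ref{120}, $X_{17}:=\mathcal{Q}\backslash Z_\lambda$ is an oriented domino with Euler characteristic $16\cdot\frac{17}{2}\cdot\frac18=17$.

Each uncoloured facet is a right-angled dodecahedron whose faces are four-coloured by the neighbouring facets.
So it contributes one copy of $L_{16}$ to $\partial Z_\lambda$.
The group $\mathcal{Q}$ permutes these $24$ components freely, and three remain in the quotient.
\end{proof}

\section{Main theorems}
\subsection{A closed orientable manifold of Euler characteristic $12$}
By Proposition \ref{L}, we can glue the two copies of $L_8$ in $\partial X_{12}$ by an isometry which reverses the boundary orientation.
The result is an oriented domino $Y$ with $\chi(Y)=12$ and $\partial Y=N_4\sqcup(-N_4)$.
For $j\geq1$, a chain of $j$ copies of $Y$ is an oriented domino $Y_j$ with
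\begin{equation}
\chi(Y_j)=12j,\qquad\partial Y_j=N_4\sqcup(-N_4).
\label{Yj}
\end{equation}

\begin{theo}
\label{small}
There is a closed connected orientable hyperbolic $4$-manifold of Euler characteristic $12$, that is, of volume $16\pi^2$.
More generally, there is one of Euler characteristic $12j$ for every $j\geq1$.
\end{theo}

\begin{proof}
Glue the two boundary components of $Y_j$ by the identity of $N_4$.
By (\ref{Yj}), this map reverses the boundary orientation, and Proposition \ref{glue} applies.
\end{proof}

\subsection{The volume spectrum}
We now combine the three dominoes.
As in \cite{U}, the invariant of the result depends only on the numbers of pieces.

\begin{prop}
\label{family}
Let $j,m\geq0$ be integers.
\begin{enumerate}
\item There is a closed connected hyperbolic $4$-manifold with $\chi=24+12j+17m$.
If $m\geq1$, there is also one with $\chi=17m$.
\item There is a closed connected orientable hyperbolic $4$-manifold with $\chi=48+12j+34m$.
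\end{enumerate}
\end{prop}

\begin{proof}
We use Proposition \ref{glue} throughout.
Joining two boundary components through an empty chain means gluing them directly.

(1)\; Close one boundary component of $X_{17}$ by the free involution of Proposition \ref{L}.
This gives a domino $X'$ with $\chi(X')=17$ which is bounded by two copies of $L_{16}$.
A cycle of $m\geq1$ copies of $X'$ is a closed manifold with $\chi=17m$.

Next take $X_{24}$.
Join its two copies of $L_{16}$ through a chain of $m$ copies of $X'$, join its two copies of $N_4$ through $Y_j$, and close $E_0$ by its free involution.
The result is closed and connected, and has $\chi=24+12j+17m$.

(2)\; Since $L_{16}$ has an orientation reversing isometry, any two boundary components isometric to $L_{16}$ can be glued compatibly with given orientations.
Glue two copies of $X_{17}$ in this way along two pairs of boundary components.
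This gives an oriented domino $X''$ with $\chi(X'')=34$ which is bounded by two copies of $L_{16}$.

Take $X_{24}$ and a second copy $-X_{24}$ with the opposite orientation.
Choose one component of $E$ which is isometric to $N_4$.
Its two copies in $X_{24}\sqcup(-X_{24})$ are $N_4$ and $-N_4$, in some order, so by (\ref{Yj}) we can join them through $Y_j$ compatibly with the orientations.
Glue every other component of $E$ to its copy in $-X_{24}$ by the identity.
Four copies of $L_{16}$ remain.
Glue two of them to each other, and join the other two through a chain of $m$ copies of $X''$.
The result is closed, connected and oriented, and has $\chi=48+12j+34m$.
\end{proof}

\begin{theo}
\label{main}
\begin{enumerate}
\item Every integer $k\geq200$ is the Euler characteristic of a closed connected hyperbolic $4$-manifold.
\item Every even integer $k\geq208$ is the Euler characteristic of a closed connected orientable hyperbolic $4$-manifold.
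\end{enumerate}
\end{theo}

\begin{proof}
(1)\; Choose $m$ with $0\leq m\leq11$ and $17m\equiv k\pmod{12}$.
Then $k-17m$ is a multiple of $12$ and is at least $200-187=13$.
So $k-17m=24+12j$ for some $j\geq0$, and Proposition \ref{family} (1) applies.

(2)\; Choose $m$ with $0\leq m\leq5$ and $34m\equiv k\pmod{12}$.
Then $k-34m$ is a multiple of $12$ and is at least $208-170=38$.
So $k-34m=48+12j$ for some $j\geq0$, and Proposition \ref{family} (2) applies.
\end{proof}

\begin{cor}
All but at most $99$ of the positive integral multiples of $4\pi^2/3$ are volumes of closed hyperbolic $4$-manifolds.
\end{cor}

\begin{proof}
By Sylvester's formula, exactly $(12-1)(17-1)/2=88$ positive integers are not of the form $12j+17m$ with $j,m\geq0$.
Every other positive integer can be written in this form with $m\leq11$.
It is realized by Theorem \ref{small} or Proposition \ref{family} (1), unless $j=1$ and $1\leq m\leq11$.
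This leaves at most $88+11$ integers, and (\ref{GB}) completes the proof.
\end{proof}

\begin{thebibliography}{99}

\bibitem{BDR} N. Bogachev, S. Douba and J. Raimbault, {\em Infinitely many commensurability classes of compact Coxeter polyhedra in $\H^4$ and $\H^5$}, arXiv:2309.07691.

\bibitem{Ch} J. G. Chen, {\em Non-cobordant hyperbolic manifolds}, arXiv:2501.11610.

\bibitem{CM} M. Conder and C. Maclachlan, {\em Compact hyperbolic $4$-manifolds of small volume}, Proc. Amer. Math. Soc. {\bf 133} (2005), 2469--2476.

\bibitem{CKV} P. Cristofori, T. Kozlovskaya and A. Vesnin, {\em Cyclic generalizations of two hyperbolic icosahedral manifolds}, Topology Appl. {\bf 159} (2012), 2071--2081.

\bibitem{Da} M. W. Davis, {\em A hyperbolic $4$-manifold}, Proc. Amer. Math. Soc. {\bf 93} (1985), 325--328.

\bibitem{DJ} M. W. Davis and T. Januszkiewicz, {\em Convex polytopes, Coxeter orbifolds and torus actions}, Duke Math. J. {\bf 62} (1991), 417--451.

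\bibitem{Ev} B. Everitt, {\em $3$-manifolds from Platonic solids}, Topology Appl. {\bf 138} (2004), 253--263.

\bibitem{GS} A. Garrison and R. Scott, {\em Small covers of the dodecahedron and the $120$-cell}, Proc. Amer. Math. Soc. {\bf 131} (2003), 963--971.

\bibitem{He} G. J. Heckman, {\em The volume of hyperbolic Coxeter polytopes of even dimension}, Indag. Math. (N.S.) {\bf 6} (1995), 189--196.

\bibitem{KMT} A. Kolpakov, B. Martelli and S. T. Tschantz, {\em Some hyperbolic three-manifolds that bound geometrically}, arXiv:1311.2993.

\bibitem{KS} A. Kolpakov and L. Slavich, {\em Hyperbolic four-manifolds, colourings and mutations}, arXiv:1507.02747.

\bibitem{Lo} C. Long, {\em Small volume closed hyperbolic $4$-manifolds}, Bull. London Math. Soc. {\bf 40} (2008), 913--916.

\bibitem{Ma} V. S. Makarov, {\em On Fedorov groups of the four- and five-dimensional Lobachevskii spaces} (Russian), Studies in General Algebra, No. 1, Kishinev State Univ., 1968, 120--129.

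\bibitem{Mar} B. Martelli, {\em Hyperbolic four-manifolds}, arXiv:1512.03661.

\bibitem{MRS} B. Martelli, S. Riolo and L. Slavich, {\em Compact hyperbolic manifolds without spin structures}, Geom. Topol. {\bf 24} (2020), 2647--2674.

\bibitem{RT1} J. G. Ratcliffe and S. T. Tschantz, {\em Gravitational instantons of constant curvature}, Classical Quantum Gravity {\bf 15} (1998), 2613--2627.

\bibitem{RT2} J. G. Ratcliffe and S. T. Tschantz, {\em The volume spectrum of hyperbolic $4$-manifolds}, Experiment. Math. {\bf 9} (2000), 101--125.

\bibitem{RSS} S. Riolo, A. Seppi and L. Slavich, {\em Convex projective manifolds, symmetric spaces and geometric decompositions}, arXiv:2607.05662.

\bibitem{St} R. Steinberg, {\em Endomorphisms of linear algebraic groups}, Mem. Amer. Math. Soc. {\bf 80} (1968).

\bibitem{U} Y. Umemoto, {\em Growth rates of cocompact hyperbolic Coxeter groups and $2$-Salem numbers}, arXiv:1306.3443; published as {\em The growth function of Coxeter dominoes and $2$-Salem numbers}, Algebr. Geom. Topol. {\bf 14} (2014), 2721--2746.

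\bibitem{Ve} A. Yu. Vesnin, {\em Three-dimensional hyperbolic manifolds of L\"obell type}, Siberian Math. J. {\bf 28} (1987), 731--734.

\bibitem{V} E. B. Vinberg, {\em Hyperbolic reflection groups}, Russian Math. Surveys {\bf 40} (1985), 31--75.

\bibitem{ZZ} T. Zehrt and C. Zehrt, {\em The growth function of Coxeter garlands in $\H^4$}, Beitr. Algebra Geom. {\bf 53} (2012), 451--460.

\end{thebibliography}

\end{document}
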